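\documentclass[reqno]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\numberwithin{equation}{section}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}

\title[Entanglement in constant depth random circuits]{Long range measurement induced entanglement in constant depth random circuits of qubits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A brickwork circuit of depth $N$ is a product of $N$ random unitary matrices, each built from independent Haar distributed two-site gates. It has been conjectured that for qubits in two dimensions there is a fixed depth beyond which measuring part of the output leaves the remaining sites entangled over arbitrarily large distances. The corresponding statement was known for large local dimension. We prove it for qubits, and for every local dimension, every lattice dimension $d\ge2$ and every pure input state. The method combines the local isotropy of the circuit with a Peierls estimate on two scales. It also gives a volume law and exponentially slow purification for monitored circuits in $d\ge 2$.
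\end{abstract}

\maketitle

\section{Introduction}
Let $\Lambda=\{1,\dots,L\}^d$ with $d\ge2$, and attach a copy of $\mathbb C^q$, $q\ge2$, to each site. The edges $\{x,x+e_i\}$ of $\Lambda$ split into $2d$ matchings, according to the direction $i$ and the parity of $x_i$. List these in any order, repeat the list periodically, and let $U_t$ be the tensor product of independent Haar distributed $q^2\times q^2$ unitary matrices, called gates, on the edges of the $t$-th matching. The brickwork circuit of depth $N$ is
\begin{equation}\label{1}
P_N=U_NU_{N-1}\cdots U_1 .
\end{equation}
Partition $\Lambda$ into sets $A,B,C$, apply $P_N$ to a unit vector $\psi$, and measure the sites of $B$ in the standard basis. The outcome $s$ has Born probability $\|\langle s|P_N\psi\|^2$ and leaves a pure state on $A\cup C$. Its reduced density matrix $\rho_A$ satisfies $\Tr\rho_A^2<1$ exactly when $A$ and $C$ are entangled.

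For a product input, sites at distance greater than $2N$ are uncorrelated before the measurement. Napp et al.~\cite{N+22} and Bao, Block and Altman \cite{BBA24} predicted, from replica calculations and numerics, that in two dimensions the measurement creates entanglement of unlimited range once $N$ exceeds a constant. This is the proposed mechanism for the hardness of simulating shallow circuits, and it has been studied experimentally \cite{Go23}. Bene Watts et al.~\cite{BGLS24} put the conjecture for qubits ($q=2$) in the form
\begin{equation}\label{2}
\langle\Tr\rho_A^2\rangle\le1-c\qquad(N\ge N_0).
\end{equation}
Here $A$ is one site, $B$ is a surrounding square of any size, the average is over gates and outcomes, and $N_0$ and $c>0$ are constants.

The first rigorous results required the gates to grow with the system \cite{H+16,BGLS24}. The strongest result known to us is due to McGinley, Ho and Malz \cite{MHM25}. They obtain entanglement of order $L$ between opposite sides of the square at constant depth in several architectures, among them the brickwork with $q$ a sufficiently large constant. A large $q$ can be simulated by grouping qubits, but the resulting circuit is not the ensemble \eqref{1} with $q=2$.

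In Section \ref{S4.2} we prove \eqref{2} for all $q\ge2$ and $d\ge2$, for every $\psi$, and for all non-empty $A$ and $C$. In particular $A$ and $C$ may be single qubits at any distance. This is deduced from a bound proved in Section \ref{S4.1}: if $A$ and $C$ contain parallel plates of side $r$ and of a certain fixed thickness, then
\begin{equation}\label{3}
\big\langle(\Tr\rho_A^2)^{1/2}\big\rangle\le e^{-cr^{d-1}}\qquad(N\ge N_0).
\end{equation}
In Section \ref{S4.3} the same estimates are applied to circuits measured at a small rate throughout the evolution. For $d\ge2$ they give the volume law and the slow purification predicted in \cite{LCF18,SRN19,GH20}. Slow purification had been derived for gates acting on the whole system \cite{FHH21,BSC24}.

One step of our argument resembles the use of isotropy by Forrester \cite{Fo15}, following \cite{CN84}, for the finite $N$ Lyapunov exponents of products of Gaussian and truncated unitary matrices. An isotropic factor acts in the same way on whatever the other factors supply to it, so a long product is governed by averages over single factors. The circuit \eqref{1} is only locally isotropic. In Section \ref{S2.2} we show that this still bounds the Born average by a product of averages over bounded pieces of the circuit, whatever happens outside them. From \cite{MHM25} we take the splitting of a channel into a depolarizing part and a remainder, and the grouping of the resulting terms by domain walls.

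The difficulty is that for qubits there is no small parameter. The second moment of a piece of size $\ell$ carries a large factor from its boundary, which a single domain wall of gates need not overcome. In Section \ref{S2.3} we show, by a coupling with annihilating random walks, that this factor is $e^{o(\ell^d)}$. In Section \ref{S3} we construct block variables whose disagreement costs $e^{-c\ell^d}$.

\section{Second moments for a region of the circuit}
\subsection{Known results}\label{S2.1}
Throughout, $c_1,c_2,\dots$ are positive constants depending only on $d$, and distances are in the maximum norm. A gate of $U_t$ on $\{x,y\}$ is placed at $(z,t)$, where $z=(x+y)/2$. The world line of a site is a \emph{wire}, and the part of wire $x$ between $U_t$ and $U_{t+1}$ is the \emph{leg} $(x,t)$. Past and future refer to time-directed paths along wires and through gates.

If $h:\mathbb R^d\to\mathbb R$ is $1$-Lipschitz, the set of gates with $t\le h(z)$ contains the past of each of its members. A \emph{region} is a finite set of gates
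$$
R=\{h_-(z)<t\le h_+(z)\}
$$
with $h_\pm$ both $1$-Lipschitz. No directed path leaves $R$ and returns, so $R$ is itself a circuit on the set $V$ of wires that it meets. Its \emph{inner legs} are those joining two of its gates. Our regions will stay away from the boundary of $\Lambda$.

The depolarizer at a site is the channel $\mathcal D_x(Y)=q^{-1}\mathbb I_x\otimes\Tr_xY$. Place depolarizers on some inner legs of $R$, and let $\Phi$ be the resulting random channel. Second moments of random circuits are well known to reduce to classical Markov chains \cite{HL09}. We use the basis of locally symmetric and antisymmetric states, as in \cite{BAC25}, and recall the calculation.

Let $\Pi_\pm$ be the projections onto the symmetric and antisymmetric parts of $\mathbb C^q\otimes\mathbb C^q$. For $a\in\{\pm1\}^V$ put
$$
\Pi_a=\bigotimes_{x\in V}\Pi_{a_x},\qquad \omega_a=\frac{\Pi_a}{\Tr\Pi_a},\qquad
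\pi(a)=\frac{\Tr\Pi_a}{q^{2|V|}}=\prod_{x\in V}\frac{1+a_x/q}{2}.
$$
Each factor in $\pi(a)$ lies in $[1/4,3/4]$. By Schur's lemma, averaging two copies of a Haar unitary replaces an operator by multiples of the identity on the symmetric and antisymmetric subspaces, preserving the trace on each. For a gate on $\{x,y\}$ these are the subspaces $a_xa_y=\pm1$. The first gate on each wire also absorbs an independent one-site Haar unitary. Hence
\begin{equation}\label{2.1}
\langle\Phi\otimes\Phi\rangle(Y)=\sum_{a,b}\Tr(\Pi_aY)\,T(a,b)\,\omega_b ,
\end{equation}
where $T$ is the transition matrix of the following moves, made in the order of the circuit.
\begin{itemize}
\item A gate on $\{x,y\}$ resamples $(a_x,a_y)$ from $\pi$, conditional on $a_xa_y$.
\item A depolarizer on wire $x$ resamples $a_x$ from $\pi$.
\end{itemize}
Both moves are conditional expectations, and so are orthogonal projections on $L^2(\pi)$. Thus $\pi$ is stationary, and the time reversed chain makes the same moves in the opposite order.

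\subsection{Local isotropic property}\label{S2.2}
A \emph{probe} $u$ is a set of $m$ legs at a common time. A family of disjoint probes will be specified in Section \ref{S3.2}. Write $\mathcal D_u$ for the product of the depolarizers on $u$, and $D_u$ for the corresponding move of the chain.

Given a colouring $\eta$ of finitely many probes, insert $\mathcal D_u$ at each black probe and ${\rm id}-\mathcal D_u$ at each white probe. To \emph{insert a function} $f(\eta)$ means to sum the resulting circuits with coefficients $f(\eta)$. This is linear in $f$, and probes on which $f$ does not depend drop out. A \emph{monomial} is the indicator that all probes in a given set are black. Inserting it simply adds depolarizers.

Let $f$ take values in $\{0,1\}$ and depend on probes made of inner legs of $R$, and write $\Phi[f]$ for the result of inserting it. Depolarizing either factor of $\Pi_\pm/\Tr\Pi_\pm$ has the same effect as depolarizing both. So on the span of the $\omega_a$ the map $\mathcal D_u\otimes({\rm id}-\mathcal D_u)$ vanishes, while $({\rm id}-\mathcal D_u)^{\otimes2}$ acts as $1-D_u$. As $f^2=f$, formula \eqref{2.1} holds for $\Phi[f]$, with the matrix $T[f]$ obtained by inserting $f$ in the chain by means of $D_u$ and $1-D_u$. The Hermitian matrix
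$$
J=q^{|V|}\sum_{i,j}|i\rangle\langle j|\otimes\Phi[f](|i\rangle\langle j|)
$$
therefore satisfies $\langle J\otimes J\rangle=\sum_{a,b}\pi(b)^{-1}T[f](a,b)\,\Pi_a\otimes\Pi_b$. The operator norm of this average is
\begin{equation}\label{2.2}
\Gamma(R,f):=\max_{a,b}\frac{|T[f](a,b)|}{\pi(b)} .
\end{equation}

We now return to the whole circuit. With Section \ref{S4.3} in mind, we allow the input to be any density matrix, and we let each leg be measured in the standard basis independently with probability $p$, before any insertion on that leg. The problem \eqref{2} has $p=0$. Let $s$ list all the outcomes, including those on $B$, and let $Y_s[f]$ be the unnormalised output on $A$ when $f$ is inserted and $C$ is traced out. With $\|\cdot\|_2$ the Hilbert--Schmidt norm, define the seminorm
\begin{equation}\label{2.3}
\mathcal N(f)=\Big\langle\sum_s\|Y_s[f]\|_2\Big\rangle ,
\end{equation}
where the average is over the gates and the positions of the measurements. Since $\Tr Y_s[1]$ is the Born probability of $s$, the left side of \eqref{3} equals $\mathcal N(1)$.

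\begin{lemma}\label{Liso}
Fix the positions of the measurements. Let $R_1,\dots,R_k$, $k\ge0$, be disjoint regions with no measured inner legs. Let $f_i$ be a $\{0,1\}$-valued function of probes made of inner legs of $R_i$, and let $g$ be a monomial. Then
$$
\mathcal N(gf_1\cdots f_k)\le\prod_{i=1}^k\Gamma(R_i,f_i)^{1/2},
$$
where $R_i$ carries those depolarizers of $g$ that lie on its inner legs.
\end{lemma}

\begin{proof}
Fix the gates outside the regions. Everything outside is completely positive. For each choice of its Kraus operators, contracting the outside network gives a tensor whose indices are $A$ and the legs entering and leaving the regions. Summing the associated rank one matrices, and rescaling, gives a matrix $X_s\ge0$ such that, whatever maps are placed in the regions,
$$
Y_s=\Tr_{\rm legs}\big(X_s\,(\mathbb I_A\otimes J_1^T\otimes\cdots\otimes J_k^T)\big).
$$
First place the bare gates in the regions, so that $\sum_s\Tr Y_s=1$. By isotropy, an averaged region sends every state to the maximally mixed state, which says that $\langle J_i\rangle$ is the identity. Hence $\sum_s\Tr X_s=1$.

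Now make the insertions, and average over the independent gates of the regions. With $\mathbb S_A$ the swap of two copies of $A$,
$$
\langle\Tr Y_s^2\rangle=\Tr\Big((X_s\otimes X_s)\Big(\mathbb S_A\otimes\bigotimes_i\langle J_i\otimes J_i\rangle^T\Big)\Big)
\le(\Tr X_s)^2\prod_i\Gamma(R_i,f_i).
$$
Take square roots, use Jensen's inequality, and sum over $s$.
\end{proof}

\subsection{Two coupling estimates}\label{S2.3}
Run two copies of the chain, and call a site where they differ a \emph{discrepancy}. At a depolarizer, or at a gate containing zero or two discrepancies, both copies can be given the same outcome. No discrepancy then remains there.

At a gate containing one discrepancy, one copy produces $+-$ or $-+$ with equal probabilities. The other produces $++$ or $--$, the latter with probability $(q-1)^2/(2q^2+2)\in[1/10,1/2]$. Exactly one discrepancy remains. Independent outcomes put it at each end of the gate with probability $1/2$; we call this the \emph{free} coupling. A maximal coupling of the signs at one end puts it at the other end with probability at least $3/5$. By mixing the two, we can send it to a prescribed end with probability exactly $3/5$; we call this the \emph{steered} coupling. In either case the discrepancies follow independent random walks, whose law does not depend on $q$, until they are removed.

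\begin{lemma}\label{Lflip}
Let $x,y$ be neighbouring wires of a region without depolarizers. Suppose that the region contains every gate reachable in $H$ steps from the legs on which $x$ and $y$ enter it. If $a$ and $a'$ differ exactly at $x$ and $y$, then $T(a,\cdot)$ and $T(a',\cdot)$ are at total variation distance at most $c_1e^{-c_2H}$.
\end{lemma}

\begin{proof}
Steer each discrepancy to the end of its gate that is nearer to $x$ in the direction of the gate. It suffices to show that, for two independent walks with this rule on $\mathbb Z^d$, the time until they share a gate has an exponential tail.

For one walk and one direction $i$, let $\xi\in\mathbb Z+1/2$ be the $i$-th coordinate, relative to $x$, of the midpoint of its next gate in direction $i$. The two matchings in this direction alternate. So each such gate changes $\xi$ by $\pm1$, in the direction of the origin with probability $3/5$.

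Observed once per period, the pair of walks is an irreducible aperiodic chain on $\mathbb Z^{2d}$. Let $F$ be the sum of $(6/5)^{|\xi|}$ over both walks and all directions. Since $\frac35\cdot\frac56+\frac25\cdot\frac65=\frac{49}{50}$, the expected value of $F$ after one period is at most $\frac{49}{50}F+O(1)$. Also $F$ has finite sublevel sets. Under this geometric drift condition the hitting time of any given state has an exponential moment \cite[Ch.~15]{MT09}. We apply this to the state $(x,x)$, which can only be reached by sharing a gate. Up to translation there are finitely many starting situations, so the constants are uniform.
\end{proof}

The \emph{diamond} of radius $\varrho$ and centre $(z_0,t_0)$ is the region with
$$
h_\pm(z)=t_0\pm(\varrho-|z-z_0|)/2 .
$$
Its \emph{core} is the concentric diamond of radius $\varrho/2$. The remaining gates with $t\le t_0$ form the \emph{lower shell}, and those with $t>t_0$ the \emph{upper shell}. The circuit can be run in the order lower shell, core, upper shell.

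\begin{lemma}\label{Lshell}
Let $\epsilon>0$, and let $\varrho$ be large in terms of $\epsilon$ and $d$. For either shell, with any set of depolarizers, $T(a,b)\le e^{\epsilon\varrho^d}\pi(b)$ for all $a,b$.
\end{lemma}

\begin{proof}
By time reversal it is enough to treat the lower shell. Let $v\sim(2\varrho)^d$ be the number of wires, and fix a small $\gamma>0$. Use the free coupling between the chain started at $a$ and a stationary copy. We claim that for large $\varrho$
\begin{equation}\label{2.4}
\Pr(\text{more than $\gamma v$ discrepancies survive})\le4^{-v}.
\end{equation}
Since $\pi(b)\ge4^{-v}$, and changing one sign alters $\pi$ by a factor at most $3$, this gives
$$
T(a,b)\le\pi(b)\Big(1+\sum_{j\le\gamma v}\binom vj3^j\Big),
$$
and the lemma follows on taking $\gamma$ small.

To prove \eqref{2.4}, attach an independent free walk to each initial discrepancy, and continue it after the discrepancy is removed. The walks of two survivors never share a gate. The height $t-h_-(z)$ of a walk increases by between $1/2$ and $3/2$ at each step. Let $\tau$ be a large constant, to be chosen in terms of $\gamma$ and $d$. A walk starting in $|z-z_0|\le\varrho-10\tau$ remains in the shell until its height exceeds $\tau$, and for large $\varrho$ at most $\gamma v/2$ walks start elsewhere. So the event in \eqref{2.4} provides $k=\lceil\gamma v/2\rceil$ walks, no two of which share a gate up to height $\tau$. There are at most $2^v$ choices of these walks, and we fix one.

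Tile $\mathbb Z^d$ by cubes of side $K=\lceil(8/\gamma)^{1/d}\rceil$. For large $\varrho$, at most $k/2$ cubes meet the wires. When the walks pass a given height, they therefore include at least $k/4$ disjoint pairs whose two members are in a common cube. The members of a pair pass this height within time $O(K)$ of each other. They share a gate within $O(K)$ further steps if one stays in place and the other follows a shortest path to it, waiting at most $2d$ steps for each edge. Thus each pair meets within a further height $c_3K$ with probability at least $e^{-c_4K}$, independently of the other pairs.

Applying the Markov property at the successive multiples of $c_3K$, we bound the left side of \eqref{2.4} by
$$
2^v\big(1-e^{-c_4K}\big)^{(k/4)\lfloor\tau/(c_3K)\rfloor}.
$$
This is at most $4^{-v}$ when $\tau$ is large enough.
\end{proof}

\section{A Peierls estimate on two scales}\label{S3}
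\subsection{Exploration of a colouring}
The insertions at white probes are not positive, so union bounds on events are not available, and we need exact identities. For a black and white colouring of a grid, call an edge \emph{broken} if its ends have different colours. A \emph{cylinder} is the indicator that certain specified vertices have prescribed colours. It \emph{exhibits} the broken edges whose two ends are both specified. Let $\chi_S$ be the indicator that more than half of the set $S$ is white.

\begin{lemma}\label{Lexp}
Let $\nu\ge1$ and $0<\kappa\le1$. In a cube of side $K$ in $\mathbb Z^{\nu+1}$, let $S$ and $S'$ each have at least $\kappa K^\nu$ points, and let each lie in a slice on which the last coordinate is constant. Put $w=(4\nu+3)K^\nu$. Then $\chi_S(1-\chi_{S'})$ is a sum of at most $2^w$ cylinders, each specifying at most $w$ vertices and exhibiting at least $\kappa^2K^\nu/16$ broken edges.
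\end{lemma}

\begin{proof}
Let $k=\lceil\kappa^2K^\nu/16\rceil$, and call a line in the last direction a column. First reveal the colours on the connected set $G_0$ formed by the two slices and one column. Then, as long as fewer than $k$ broken edges are exhibited and one of them lies on a unit square with an unrevealed vertex, reveal the first such vertex in some fixed order. At most $3K^\nu+4\nu k\le w$ vertices are revealed. The possible results give a partition of all colourings into at most $2^w$ cylinders, on each of which $\chi_S(1-\chi_{S'})$ is constant.

Suppose that it equals $1$ on a cylinder whose set $E$ of exhibited edges has $|E|<k$. A unit square containing an edge of $E$ is then fully revealed, so every unit square contains an even number of edges of $E$. The unit squares generate the cycles of the grid. Hence $E$ is the set of all broken edges of some colouring $\eta'$, which we can take to agree with the revealed colours on $G_0$.

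At most $|E|\le\kappa K^\nu/4$ columns contain both colours of $\eta'$. At least half of $S$ is white and at least half of $S'$ is black, so there are at least $\kappa K^\nu/4$ entirely white columns and as many entirely black ones. In any slice, join each white vertex to each black vertex by changing the coordinates in turn. An edge lies on at most $K^{\nu+1}$ of these paths, so the slice contains at least $\kappa^2K^{\nu-1}/16$ edges of $E$. Summing over the $K$ slices gives $|E|\ge k$, a contradiction.
\end{proof}

\subsection{Neighbouring probes}\label{S3.2}
Take integers $m$ and $M\ge4m$. For $u=(i,j)\in\mathbb Z^d\times\mathbb Z$ put $t_u=jM$, and put $x_u=8Mi$ for $j$ even and $x_u=8Mi+4Me_1$ for $j$ odd. The probe $u$ consists of the legs $(x_u+le_1,t_u)$, $0\le l<m$. Probes are neighbours if their indices are neighbours in $\mathbb Z^{d+1}$. The shift for odd $j$ makes all neighbours spacelike separated.

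For neighbours $u,v$, let $\Sigma$ be the segment from $x_u$ to $x_v$, which has length $4M$ or $8M$. Choose a $\frac12$-Lipschitz function $h$, with values between $t_u$ and $t_v$, equal to $t_u$ within distance $M$ of $x_u$ and to $t_v$ within distance $M$ of $x_v$. The \emph{lens} of $u,v$ is the region with
$$
h_\pm(z)=h(z)\pm\big(M-{\rm dist}(z,\Sigma)\big)/2 .
$$
For large $M$ the legs of $u$ and $v$ are inner legs, and they cross the surface $h$. No other probe touches the lens.

\begin{lemma}\label{Llens}
Let $M$ be large in terms of $m$ and $d$, and let $f$ be the indicator that $u$ is white and $v$ is black. For the lens of $u,v$, the norm of $T[f]$ on $L^2(\pi)$ is at most $2^{1-m}$.
\end{lemma}

\begin{proof}
We have $T[f]=T_-(1-D_u)D_vT_+$, where the contractions $T_-$ and $T_+$ belong to the parts below and above $h$. Let $\|F\|=1$ and $\phi=T_+F$.

The sites of $\Sigma$, $u$ and $v$ form a connected set of at most $9M$ sites. Lemma \ref{Lflip} applies to $T_+$ at each of its edges, with $H=\lfloor M/10\rfloor$. Let $a^E$ be $a$ with the signs reversed on an even subset $E$ of the $2m$ sites of $u$ and $v$. We can pass from $a$ to $a^E$ by at most $9M$ reversals along edges. So $T_+(a,\cdot)$ and $T_+(a^E,\cdot)$ can be coupled to agree except with probability $\zeta$, where $\zeta\to0$ as $M\to\infty$, uniformly in $a$. By the Cauchy--Schwarz inequality
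$$
|\phi(a)-\phi(a^E)|^2\le2\zeta\big((T_+|F|^2)(a)+(T_+|F|^2)(a^E)\big),
$$
and the mean of the right side under $\pi$ is at most $2\zeta(1+9^m)$.

Write $a_u$ and $a_v$ for the products of the signs on $u$ and $v$. Let $\bar\phi$ be the conditional expectation of $\phi$ given $a_ua_v$ and the signs outside $u\cup v$. Then $\bar\phi(a)$ is an average of the values $\phi(a^E)$, so $\|\phi-\bar\phi\|\le2^{-m}$ for large $M$. Moreover $\bar\phi=\alpha+\beta a_ua_v$, where $\alpha,\beta$ depend only on the outside signs, and
$$
(1-D_u)D_v\bar\phi=q^{-m}\beta\,(a_u-q^{-m}).
$$
The squared norm of this function is $q^{-2m}(1-q^{-2m})\|\beta\|^2$. This is at most $q^{-2m}$, since $(1-q^{-4m})\|\beta\|^2\le\|\bar\phi\|^2\le1$. Adding the two contributions gives the lemma.
\end{proof}

\subsection{Neighbouring blocks}
Lemma \ref{Llens} bounds an $L^2$ norm, whereas Lemma \ref{Liso} requires the larger quantity \eqref{2.2}. To bridge the gap we pass to a second scale. Take an integer $n$ and put $\ell=8Mn$. The \emph{block} with index $(I,j)\in\mathbb Z^{d+1}$ consists of the $n^d$ probes $(i,nj)$ with $i\in nI+[0,n)^d$. Its base point is $(\ell I,\ell j/8)$. It is white if more than half of its probes are white, and black otherwise. To two neighbouring blocks we assign the diamond of radius $10\ell$ centred at the base point of the one with the smaller index.

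\begin{prop}\label{Pblock}
Let $\delta>0$, and choose $m$, then $M$, then $n$ sufficiently large in terms of $\delta$ and $d$. Let $R$ be the diamond of two neighbouring blocks, carrying the depolarizers of any monomial, and let $f$ be the indicator that a given one of the two is white and the other black. Then
$$
\Gamma(R,f)\le\delta^{2n^d}.
$$
\end{prop}

\begin{proof}
The two blocks lie in slices of a cube of probes of side $2n$. This cube and the lenses of its edges lie inside the core. Factor $T[f]=T_{\rm low}T_{\rm core}[f]T_{\rm up}$. Then $T[f](a,b)/\pi(b)$ is the matrix element of $T_{\rm core}[f]$ in $L^2(\pi)$ between the functions $T_{\rm low}(a,\cdot)/\pi(\cdot)$ and $T_{\rm up}(\cdot,b)/\pi(b)$. These are non-negative and have mean one. By Lemma \ref{Lshell} with $\epsilon=(80M)^{-d}$, they are at most $e^{n^d}$ for large $n$, and hence so are their squared norms. Therefore
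\begin{equation}\label{3.1}
\Gamma(R,f)\le e^{n^d}\,\|T_{\rm core}[f]\|_{L^2(\pi)} .
\end{equation}

By Lemma \ref{Lexp} with $\nu=d$ and $\kappa=2^{-d}$, the function $f$ is a sum of at most $e^{c_5n^d}$ cylinders of probes, each exhibiting at least $c_6n^d$ broken edges. Fix one cylinder. Its operator is a product of orthogonal projections. If the monomial contains a probe specified by the cylinder, the extra factor $D_u$ either changes nothing or makes the product zero.

Among the exhibited edges select at least $c_7n^d$ that have the same direction and whose lower ends $(i,j)$ are congruent modulo $3$ in every coordinate. Selected lenses with different $j$ occupy disjoint intervals of time. Those with the same $j$ lie in a common time interval of length $2M$ and are more than $10M$ apart, so no directed path joins two of them. The operations can thus be ordered so that those of each selected lens are consecutive. By Lemma \ref{Llens} the product has norm at most $2^{(1-m)c_7n^d}$.

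It follows that \eqref{3.1} is at most $(e^{1+c_5}2^{(1-m)c_7})^{n^d}$, which gives the result for large $m$.
\end{proof}

\subsection{Majorities of blocks}
Let $N\ge13\ell$. Call a block \emph{admissible} if its time lies in $[6\ell,N-6\ell]$ and the cube of radius $12\ell$ about $\ell I$ lies in $\Lambda$. Say that it is \emph{under} $A$ if this cube lies in $A$, and similarly for $C$. The admissible blocks form a box in $\mathbb Z^{d+1}$, whose spatial side we denote by $K_*$. The latest of them are the \emph{top} blocks and the earliest are the \emph{bottom} blocks. These are within time $7\ell$ of the end and of the start of the circuit respectively. From now on $\chi_S$ refers to the colours of blocks.

\begin{prop}\label{Pmaj}
There are $m,M,n$ and $p_0>0$, depending only on $d$, such that the following hold for $p\le p_0$.
\begin{enumerate}
\item Let $S,S'$ satisfy the hypotheses of Lemma \ref{Lexp} with $\kappa=5^{-d}$, in a cube of admissible blocks of side $K$ and dimension $\nu+1\in\{d,d+1\}$. Then $\mathcal N(\chi_S-\chi_{S'})\le2e^{-K^\nu}$.
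\item If $S$ consists of top blocks under $A$, then $\mathcal N(1-\chi_S)\le e^{-|S|}$.
\item If $S$ consists of top blocks under $C$, then $\mathcal N(\chi_S)\le e^{-|S|}$. The same holds for bottom blocks if the input is maximally mixed.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\delta$ be small in terms of $d$, and choose $m,M,n$ by Proposition \ref{Pblock}, with also $2^{1-m/4}\le\delta$. The \emph{cone} of a top block is the future of its legs, and that of a bottom block is their past, these legs being included. Call a diamond or cone \emph{clean} if none of its legs is measured at an intermediate step; for a diamond only inner legs count. Each has $O(\ell^{d+1})$ legs. So we can choose $p_0$ such that it is unclean with probability at most $\delta^{n^d}$.

Writing the indicator of a white probe as one minus that of a black probe, we can expand the indicator of either colour of a block in monomials. The absolute values of the coefficients sum to at most $3^{n^d}$.

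(1) Consider a cylinder that specifies at most $w$ blocks and exhibits $k$ broken edges. Select at least $c_8k$ of these edges with disjoint diamonds. Given the positions of the measurements, retain the selected edges with clean diamonds, and expand the colours of all other specified blocks in monomials. By Lemma \ref{Liso} and Proposition \ref{Pblock}, each retained edge contributes a factor $\delta^{n^d}$. Disjoint diamonds are clean independently, so on averaging over the positions we find that the cylinder has seminorm at most
\begin{equation}\label{3.2}
3^{wn^d}\big(2\delta^{n^d}\big)^{c_8k}.
\end{equation}
By Lemma \ref{Lexp} it follows that
$$
\mathcal N\big(\chi_S(1-\chi_{S'})\big)\le\big(6^{4\nu+3}(2\delta)^{c_8\kappa^2/16}\big)^{n^dK^\nu}\le e^{-K^\nu}.
$$
Interchange $S$ and $S'$ and subtract.

(2) The function $1-\chi_S$ is a sum of at most $2^{|S|}$ cylinders on $S$, each having at least $|S|/2$ black blocks. In each cylinder select at least $c_9|S|$ black blocks whose cones use disjoint wires. Retain those with clean cones, and expand the colours of the other blocks in monomials.

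The gates of the retained cones can be performed last. They then act unitarily on $A$, so they can be omitted without changing $\|Y_s\|_2$. The insertions at the retained blocks now act directly on matrices $Y_s'\ge0$ with $\sum_s\Tr Y'_s=1$. These insertions are commuting orthogonal projections for the Hilbert--Schmidt inner product. Also, depolarizing $l$ sites of $Y_s'$ leaves a matrix of Hilbert--Schmidt norm at most $q^{-l/2}\Tr Y'_s$. A black block has at most $2^{n^d}$ colourings of its probes, each of which depolarizes at least $mn^d/2$ sites. So each retained block contributes a factor at most $(2^{1-m/4})^{n^d}\le\delta^{n^d}$. Averaging as in \eqref{3.2} gives
$$
\mathcal N(1-\chi_S)\le\big(6(2\delta)^{c_9}\big)^{n^d|S|}\le e^{-|S|}.
$$

(3) Argue as in (2), selecting white blocks. Each contains a white probe $u$. For a top block under $C$ with a clean cone, the gates of the cone disappear under $\Tr_C$, and the term vanishes because $\Tr_u\circ({\rm id}-\mathcal D_u)=0$. For a bottom block with a clean cone, the gates of the cone can be performed first. They fix the maximally mixed state, which ${\rm id}-\mathcal D_u$ annihilates. In both cases the factor $\delta^{n^d}$ for a retained block is replaced by zero.
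\end{proof}

\section{Bounds on the entanglement}
Fix the parameters of Proposition \ref{Pmaj}, and put $N_0=13\ell$ and $r_0=60\ell$. These numbers depend only on $d$.

\subsection{Entanglement between distant plates}\label{S4.1}

\begin{theorem}\label{T1}
Let $d,q\ge2$, $N\ge N_0$, $r\ge r_0$ and $0\le p\le p_0$. Suppose that $A$ and $C$ each contain a translate of $[1,r]^{d-1}\times[1,r_0]$. Then \eqref{3} holds for every input, with $c>0$ depending only on $d$.
\end{theorem}

\begin{proof}
We work in the $d$-dimensional cube of top blocks, which has side $K_*$. A \emph{face} is a $(d-1)$-dimensional cube of these blocks on which $I_d$ is constant. There are faces $S$ under $A$ and $S'$ under $C$ of side $K=\lceil r/(2\ell)\rceil\ge30$. Write
\begin{equation}\label{4.1}
1=(1-\chi_S)+(\chi_S-\chi_{S'})+\chi_{S'} .
\end{equation}
By Proposition \ref{Pmaj}, the first and last terms each have seminorm at most $e^{-K^{d-1}}$.

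Enlarge $S$ through nested faces of sides $\min(2^jK,K_*)$, $j=0,1,\dots$, until it fills its slice, and do the same for $S'$. Two consecutive faces lie in a $d$-dimensional cube whose side is that of the larger face. The two full slices lie in the cube of side $K_*$. So Proposition \ref{Pmaj}(1) applies, with $\nu=d-1$, to every step of this chain from $S$ to $S'$. Telescoping the middle term of \eqref{4.1} gives
$$
\mathcal N(1)\le2e^{-K^{d-1}}+6\sum_{K'\ge K}e^{-(K')^{d-1}}\le14e^{-K^{d-1}}\le e^{-K^{d-1}/2}.\qedhere
$$
\end{proof}

The largest eigenvalue of $\rho_A$ is at most $(\Tr\rho_A^2)^{1/2}$. Hence, except with probability $e^{-cr^{d-1}/2}$, the von Neumann entropy and all R\'enyi entropies of $\rho_A$ are at least $cr^{d-1}/2$. For a product input, fixed $N$ and $A$ equal to the plate, this is the largest possible order in $r$.

\subsection{Entanglement between two sites}\label{S4.2}

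\begin{theorem}\label{T2}
Let $d,q\ge2$ and $p=0$. There is $c>0$, depending only on $d$ and $q$, such that
$$
\langle\Tr\rho_A^2\rangle\le1-c
$$
for every $N\ge N_0$, every $L$, every pure input, and every partition of $\Lambda$ with $A$ and $C$ non-empty.
\end{theorem}

\begin{proof}
Measuring further sites of $C$ writes $\rho_A$ as a mixture, and so cannot decrease the mean of $\Tr\rho_A^2$. The same is true for sites of $A$, because $\Tr\rho_A^2=\Tr\rho_C^2$. We may therefore take $A=\{x\}$ and $C=\{y\}$.

Choose a cube in $\Lambda$ of side $\min(r_0,L)$ containing $x$. Let $W_x$ consist of the gates inside this cube in the last $2d$ steps, together with all gates in their future. Their edges form a connected graph on a set of sites $V_x$ containing the cube. Define $W_y$ and $V_y$ likewise, and put $W=W_x\cup W_y$ and $V=V_x\cup V_y$. The sizes of $W$ and $V$ are bounded in terms of $d$.

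We may first apply the gates outside $W$ and measure $\Lambda\setminus V$. This leaves a unit vector $\varphi$ on $V$, independent of the gates of $W$. Then apply $W$ and measure $V\setminus\{x,y\}$. The outcome $s$ leaves an unnormalised vector $\varphi_s$ on $\{x,y\}$, and has probability $\|\varphi_s\|^2\le1$. Thus
$$
\|\varphi_s\|^2(1-\Tr\rho_A^2)\ge\|\varphi_s\|^4(1-\Tr\rho_A^2)=2\big\|(\Pi_-\otimes\Pi_-)\varphi_s^{\otimes2}\big\|^2 .
$$
Sum over $s$ and average over $W$ by \eqref{2.1}. Let $b^*$ have minus signs exactly at $x$ and $y$, and let $\lambda(a)=\|\Pi_a\varphi^{\otimes2}\|^2$, which is a probability distribution. Conditionally on $\varphi$, we obtain
\begin{equation}\label{4.2}
\langle1-\Tr\rho_A^2\rangle\ge2\Big(\frac2{q+1}\Big)^{|V|-2}\sum_a\lambda(a)\,T(a,b^*).
\end{equation}

Each gate keeps both signs with probability at least $1/10$, and reverses both with probability at least $1/10$. In a connected graph, any even set of signs can be reversed by reversals along edges, made in any order. Hence $T(a,b^*)\ge10^{-|W|}$ whenever $a$ and $b^*$ have the same product on each component of the graph of $W$. The vector $\varphi^{\otimes2}$ is symmetric, so the product of all the signs is $+1$ under $\lambda$. If $V_x$ meets $V_y$ there is one component, and the proof is complete.

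Otherwise we need the product on $V_x$ to be $-1$. Under $\lambda$ this has probability $(1-\Tr\sigma^2)/2$, where $\sigma$ is the reduced state of $\varphi$ on $V_x$. The gates of $W$ do not change the spectrum of $\sigma$. So Theorem \ref{T1}, applied to the sets $V_x$ and $V_y$ with $r=r_0$, bounds $\langle\Tr\sigma^2\rangle$ by a constant less than $1$. Averaging \eqref{4.2} over $\varphi$ gives the result.
\end{proof}

\subsection{Monitored circuits}\label{S4.3}

\begin{theorem}\label{T3}
Let $d,q\ge2$ and $0\le p\le p_0$, and let $B$ be empty. The following hold with $c>0$ depending only on $d$.
\begin{enumerate}
\item If $A$ is a cube of side $r$, with $r_0\le r\le\min(N,L/3)$, then for every input $\langle(\Tr\rho_A^2)^{1/2}\rangle\le e^{-cr^d}$.
\item If the input is maximally mixed and $N\ge L\ge r_0$, then $\langle(\Tr\rho_\Lambda^2)^{1/2}\rangle\le Ne^{-cL^d}$.
\end{enumerate}
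\end{theorem}

\begin{proof}
In both cases the admissible blocks occupy at least $6N/\ell$ time slices, and we use Proposition \ref{Pmaj} with $\nu=d$.

In (1), $C$ contains a cube of side $r$ adjacent to $A$. Choose $d$-dimensional cubes $S$ and $S'$ of top blocks, of side $K=\lceil r/(2\ell)\rceil$, under $A$ and under this cube respectively. Both lie in a $(d+1)$-dimensional cube of admissible blocks of side $\min(5K,K_*)$. So \eqref{4.1} gives $\mathcal N(1)\le4e^{-K^d}$.

In (2), let $S_1,\dots,S_k$ be the full time slices from bottom to top, and write
$$
1=(1-\chi_{S_k})+\sum_{j<k}(\chi_{S_{j+1}}-\chi_{S_j})+\chi_{S_1}.
$$
Consecutive slices lie in a cube of side $K_*$, where $L/(2\ell)\le K_*\le L/\ell$. Hence $\mathcal N(1)\le2Ne^{-K_*^d}$.
\end{proof}

\section{Discussion}
\subsection{Finite $N$ Lyapunov exponents}
Include the measurement projections in the product \eqref{1}. It is then a product of truncated unitary matrices as in \cite[\S3]{Fo15}, but with local gates and Born weights. Write the eigenvalues of $P_N^\dagger P_N$ as $e^{2N\mu_1}\ge e^{2N\mu_2}\ge\cdots$. After normalisation these are the eigenvalues of $\rho_\Lambda$ in Theorem \ref{T3}(2).

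For $r_0\le L\le N\le e^{cL^d/2}$, they are all at most $e^{-cL^d/4}$, except with probability $e^{-cL^d/4}$. The $k$-th largest is then at least $\frac12q^{-L^d}$ for every $k\le\frac12e^{cL^d/4}$, and so
$$
0\le\mu_1-\mu_k\le\frac{L^d\log q}{2N}.
$$
At the upper end of this range of $N$, exponentially many of the leading exponents agree to exponential accuracy.

\subsection{Other gate ensembles, and the critical depth}
Apart from independence and unitarity, the proofs use only averages of polynomials of degree at most two in each gate and in its conjugate. The three theorems therefore hold when the gates are drawn from any unitary $2$-design. This includes uniformly random two-qubit Clifford gates, the other ensemble considered in \cite{BGLS24}.

The constants produced by the argument are poor. Numerical work \cite{N+22,BBA24,BGLS24} suggests that a small depth already suffices, whereas our $N_0$ is very large and our $p_0$ very small. We have not located the critical values, and the method says nothing about the behaviour near them.

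\end{document}
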